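\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf A bias in the Frobenius traces of elliptic curves
and the error term in the Ratios Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain asymptotic formulae for the trace of Frobenius, averaged
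over elliptic curves of height about $X$ and over primes $p\le x$, in
ranges where $x$ exceeds $X^{1/2}$. The average is negative: it is
asymptotic to
$$
-\frac{\overline\Omega}{4\pi^2}\,\log\frac{x}{X^{1/2}},
$$
where $\overline\Omega\asymp X^{-1/12}$ is the mean real period. These
formulae are unconditional. Under the Riemann Hypothesis for elliptic
curves, they show that the Ratios Conjecture for the family of all
elliptic curves is false with a square-root error term, and indeed
with any error term $O(X^{-\delta})$ in which $\delta>1/12$.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

For integers $a,b$ and a prime $p>3$, put
$$
\tau_p(a,b)=-\sum_{z \bmod p}\leg{z^3+az+b}{p}.
$$
Every elliptic curve $E$ over $\Q$ has exactly one model
$y^2=z^3+az+b$ with integer coefficients such that no prime $\ell$
satisfies both $\ell^4\mid a$ and $\ell^6\mid b$. For this model,
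$\tau_p(E)=\tau_p(a,b)$ is the \emph{trace of Frobenius}. Let $\cE(X)$
be the set of curves with $|a|\le X^{1/3}$ and $|b|\le X^{1/2}$; there
are $\asymp X^{5/6}$ of them.

The sum of $\tau_p(a,b)$ over all residues $a,b$ modulo $p$ is zero.
How close to zero is the mean of $\tau_p$ over $\cE(X)$ when $p$ is
larger than both sides of the box? Analytic bounds for the average
rank depend on the answer. The mean has been shown to be small, on
average over $p\le X^{\theta-\eps}$, by Brumer~\cite{Br} for
$\theta=5/9$, by Heath-Brown~\cite{HB} for $\theta=2/3$, by Baier and
Zhao~\cite{BZ} for $\theta=7/10$, and by Young~\cite{Y2}, under the
Generalized Riemann Hypothesis, for $\theta=7/9$. All of these results
are upper bounds. The lower order terms found in~\cite{Y1} for the
density of low-lying zeros come from other parts of the explicit
formula.

The most precise prediction is given by the \emph{Ratios Conjecture}
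of Conrey, Farmer and Zirnbauer~\cite{CFZ}. David, Huynh and
Parks~\cite{DHP} have worked it out for the twelve subfamilies
$\cF_{r,t}(X)$ of $\cE(X)$ defined by
$$
a\equiv r\pmod 6,\qquad b\equiv t\pmod 6\qquad(3\nmid r,\ 2\nmid t).
$$
Let $N_E$ be the conductor and $W_E$ the root number of $E$, and
normalize $L(s,E)$ to have central point $1/2$. For a family $\cG$ of
this kind, the conjecture reads
\begin{equation}\label{eq:ratios}
\begin{split}
\frac1{\#\cG(X)}&\sum_{E\in\cG(X)}
\frac{L(\frac12+\alpha,E)}{L(\frac12+\gamma,E)}=\cH(\alpha,\gamma)\\
&+\frac{\Gamma(1-\alpha)}{\Gamma(1+\alpha)}\,
\frac{\cH(-\alpha,\gamma)}{\#\cG(X)}
\sum_{E\in\cG(X)}W_E\left(\frac{N_E}{4\pi^2}\right)^{-\alpha}
+O(X^{-\delta}),
\end{split}
\end{equation}
where
$$
\cH(\alpha,\gamma)=\frac{\zeta(1+2\gamma)}{\zeta(1+\alpha+\gamma)}\,
\cA(\alpha,\gamma)
$$
and $\cA$ is an Euler product that converges absolutely for
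$\re\alpha,\re\gamma>-1/4$. In its usual form the conjecture asserts
square-root cancellation. This means $\delta=5/12-\eps$ if it is
measured against the number of curves, and $\delta=1/2-\eps$ if it is
measured against the conductor.

Fiorilli and Miller~\cite{FM} have shown that a square-root error term
cannot be improved in general, and they point out that its validity
for all families is an open question. For quadratic twists of a fixed
curve it is supported by the results of~\cite{FPS,HMM}. For cubic
fields, Cho, Fiorilli, Lee and S\"odergren~\cite{CFLS} have found a
discrepancy caused by the secondary term in the count of the fields
themselves, and they have refined the conjecture accordingly. The
count of elliptic curves in a fixed residue class has relative error
only $O(X^{-1/3})$, so no larger discrepancy can arise here in that
way.

\subsection{Our Results}

We show that a much larger discrepancy exists nevertheless, and we
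evaluate it. Let
$$
\Omega(a,b)=\int_{z^3+az+b>0}\frac{dz}{\sqrt{z^3+az+b}}
$$
be the \emph{real period}, so that
$\Omega(X^{1/3}a,X^{1/2}b)=X^{-1/12}\Omega(a,b)$. For a weight $w$ on
$\R^2$, put
$$
\Omega_w=\iint w(a,b)\Omega(a,b)\,da\,db,\qquad
S_w(p;X)=\sum_{a,b\in\Z}
w\left(\frac a{X^{1/3}},\frac b{X^{1/2}}\right)\tau_p(a,b).
$$
For smooth $w$ and $X^{1/2}\le x\le X^{2/3-\eps}$, we prove that
\begin{equation}\label{eq:intro}
\frac1x\sum_{p\le x}S_w(p;X)\log p
=-\frac{\Omega_w}{4\pi^2}\,X^{3/4}\log\frac{x}{X^{1/2}}+O(X^{3/4});
\end{equation}
see Theorem~\ref{thm:smooth}. We also obtain:
\begin{itemize}
\item a term of relative size $X^{-1/12}\log X$ in the one-level
density (Corollary~\ref{cor:density});
\item the analogue of~\eqref{eq:intro} for the family $\cE(X)$ itself,
in the shorter range $x\le X^{0.505}$ (Theorem~\ref{thm:sharp});
\item the failure of~\eqref{eq:ratios} for every $\delta>1/12$,
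whatever the factor $\cA$ may be (Theorem~\ref{thm:ratios}).
\end{itemize}
The last result assumes the Riemann Hypothesis for the functions
$L(s,E)$, which is also a standing assumption in~\cite{DHP}. The other
results are unconditional.

Secondary terms of a different origin are known for the third moment
of quadratic Dirichlet $L$-functions (Diaconu and
Whitehead~\cite{DW}) and for the total size of the $2$-Selmer groups
of elliptic curves (Shankar and Taniguchi~\cite{ST}).

\subsection{Our Method}

Fourier expansion in $a$ and $b$ leads to sums of
$\leg kp\e(h^3\overline{k}^{\,2}/p)$ over small $h$ and $k$. As
in~\cite{HB,Y2}, we use reciprocity to replace the modulus $p$ by
$k^2$. In our range the sum over $h$ can then be evaluated: it is a
complete cubic sum modulo $k^2$ times an Airy integral. We expand the
result in Dirichlet characters of $p$. The trivial character occurs
only when $\pm k$ is a fourth power times a sixth power, and these
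terms give the main term. The other characters are handled by the mean
value theorem behind the Bombieri--Vinogradov theorem.

For a box with sharp edges, large $h$ and $k$ must also be considered.
Weyl differencing reduces their contribution to a monomial congruence.
We count its solutions with multiplicative characters and the fourth
moment bound of~\cite{ACZ}, a technique that Banks and
Shparlinski~\cite{BS} have applied to curves of small height.

\subsection{Notation}

The letter $\ell$ denotes a prime, and $p$ denotes a prime greater
than $3$. We write $\e(t)=\exp(2\pi it)$, $\e_p(t)=\e(t/p)$ and
$\log^+t=\max\{\log t,0\}$, and $\|t\|$ is the distance from $t$ to
$\Z$. A bar over an integer denotes its inverse to the modulus at
hand. We put $\nu_p=1$ if $p\equiv1\pmod4$ and $\nu_p=-i$ otherwise.

A \emph{weight} $w$ is either a real smooth function of compact
support on $\R^2$, or the indicator function $\square$ of $[-1,1]^2$.
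We put
$$
\widehat w(\xi,\eta)=\iint w(a,b)\,\e(a\xi+b\eta)\,da\,db.
$$
We fix a smooth function $\omega$, supported in $[-1,1]$ and equal to
$1$ on $[-\frac12,\frac12]$. Implied constants may depend on $\eps$,
on the test functions, and on the order of a derivative. Throughout,
$X$ is large.

\section{Preliminaries}

\subsection{Character sums}

Our first tool is~\cite[Theorem~2]{ACZ}.

\begin{lemma}\label{lem:ACZ}
If $I$ is a set of $M<p$ consecutive integers, then
$$
\sum_{\substack{\chi\bmod p\\ \chi\ne\chi_0}}
\Bigl|\sum_{n\in I}\chi(n)\Bigr|^4\ll pM^2(\log p)^2 .
$$
\end{lemma}

For a primitive character $\chi$, let $f_\chi$ be its conductor, and
put
$$
\vartheta^*(x,\chi)=\max_{t\le x}\Bigl|\sum_{p\le t}\chi(p)\log p\Bigr|.
$$

\begin{lemma}\label{lem:BV}
For $x\ge2$ we have
$$
\sum_{1<f_\chi\le72x^{1/4}}f_\chi^{-2/5}\,\vartheta^*(x,\chi)
\ll x(\log x)^{-3}.
$$
\end{lemma}

\begin{proof}
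The Siegel--Walfisz theorem disposes of $f_\chi\le(\log x)^{20}$. By
Vaughan's mean value theorem (see~\cite[Chapter~28]{Dav}),
$$
\sum_{f_\chi\le Q}\vartheta^*(x,\chi)
\ll\bigl(x+x^{5/6}Q+x^{1/2}Q^2\bigr)(\log xQ)^4 .
$$
Summing over dyadic ranges, we see that the remaining characters
contribute $O\bigl(x(\log x)^{-4}+x^{59/60}(\log x)^4\bigr)$.
\end{proof}

\subsection{Cubic exponential sums}

Put
$$
C(q,c)=\sum_{h\bmod q}\e(ch^3/q),
$$
and note that $C(q,-c)=C(q,c)$. We have
\begin{equation}\label{eq:rec}
C(\ell^3q,c)=\ell^2\,C(q,c)\qquad(\ell\nmid c).
\end{equation}
Indeed, shift $h$ by multiples of $\ell^2q$ if $\ell\ne3$, and by
multiples of $3q$ if $\ell=3$. This shows that the terms with
$\ell\nmid h$ cancel, and the other terms give the right side.

For $v\in\{1,2\}$, $k\ne0$ and $p\nmid k$, we define
$$
G_{k,v}(p)=\nu_p\leg{vk}{p}\frac{C(k^2,v^2\overline p)}{|k|}.
$$
We also put $g(m)=m_1m_2^2$ if $m=m_1^2m_2^3$ with $m_1$ squarefree,
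and $g(m)=0$ if the positive integer $m$ is not of this form.

\begin{lemma}\label{lem:expand}
Fix $v\in\{1,2\}$. For each $k\ne0$ there is an expansion
$$
G_{k,v}(p)=\sum_{f_\chi\le72|k|}c_{k,\chi}\,\chi(p)\qquad(p\nmid k)
$$
in primitive characters. The coefficient of the trivial character is
$\frac12(1\mp i)\,v\,g(m)$ if $k=\pm vm^2$, and it is zero for all
other $k$. Moreover, for every $\chi$ and $K\ge2$,
$$
\sum_{0<|k|\le K}|c_{k,\chi}|\,|k|^{-1/2}\ll f_\chi^{-2/5}(\log K)^2 .
$$
\end{lemma}

\begin{proof}
Since $G_{2k,2}=2G_{k,1}$, it is enough to consider $k$ coprime to
$v$. By~\eqref{eq:rec}, for $\ell\nmid c$ we have
\begin{equation}\label{eq:local}
\ell^{-j}C(\ell^{2j},c)=\ell^{\lfloor j/3\rfloor}\cdot
\begin{cases}
1&\text{if $j\equiv0\pmod3$;}\\
\ell^{-1}C(\ell^2,c)&\text{if $j\equiv1\pmod3$;}\\
C(\ell,c)&\text{if $j\equiv2\pmod3$.}
\end{cases}
\end{equation}
Here $\ell^{-1}C(\ell^2,c)=1$ for $\ell\ne3$. Also,
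$\frac13C(9,c)=1+2\cos(2\pi c/9)$, which is $1$ plus a combination of
the two characters of order $3$ modulo $9$. Finally, $C(\ell,c)=0$
unless $\ell\equiv1\pmod3$. In that case it is a combination of the
two characters of order $3$ modulo $\ell$, with Gauss sums of modulus
$\ell^{1/2}$ as coefficients.

The Chinese Remainder Theorem gives
$$
C(k^2,c)=\prod_{\ell^j\|k}C\bigl(\ell^{2j},c\,(k/\ell^j)^4\bigr),
$$
and we also have
$$
\nu_p\leg{vk}p=\frac{1-i}2\leg{vk}p+\frac{1+i}2\leg{-vk}p .
$$
Multiplying out, we obtain the expansion. Each character $\chi$ that
occurs is, in a unique way, a product of a character of order dividing
$2$ and one of order dividing $3$. Its conductor divides
$72\prod_{\ell\mid k,\,\ell>3}\ell$.

For $\chi$ to be trivial, $\pm vk$ must be a square, so $v=1$ and
$k=\pm m^2$. The constant term of~\eqref{eq:local} is zero if
$j\equiv2\pmod3$ and is $\ell^{\lfloor j/3\rfloor}$ otherwise. The
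product of these constant terms over $\ell^j\|m^2$ is $g(m)$.

To prove the last assertion, we bound the sum by an Euler product over
$\ell\le K$. The factors at $2$ and $3$ are $O(1)$. If $\ell>3$ and
$\ell\nmid f_\chi$, only exponents $j\equiv0,4\pmod6$ occur, and the
factor is $(\ell+1)/(\ell-1)$. If $\ell>3$ and $\ell\mid f_\chi$, only
exponents $j\ge1$ occur, and by~\eqref{eq:local} the factor is at most
$3/(\ell^{1/2}-1)$. The bound now follows from Mertens' theorem.
\end{proof}

The next lemma evaluates incomplete sums in which the denominator of
the coefficient is small.

\begin{lemma}\label{lem:short}
Let $v\in\{1,2\}$ and $1\le q,H\le p^{1/2-\eps}$, where $q$ is an
integer. Let $F$ be smooth and supported in $[-H,H]$, with
$F^{(j)}\ll(qp^{\eps})^{-j}$ for all $j\ge0$. Then
$$
\sum_{h\in\Z}F(h)\,\e_p(v^2h^3\overline q)
=\frac{C(q,v^2\overline p)}{q}\int_\R F(h)\,
\e\left(\frac{v^2h^3}{pq}\right)dh+O(p^{-100}).
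$$
\end{lemma}

\begin{proof}
Since $\overline q/p+\overline p/q\equiv1/(pq)\pmod1$, the summand is
$F_1(h)\,\e(-v^2h^3\overline p/q)$, where
$F_1(h)=F(h)\,\e(v^2h^3/(pq))$. For $j=1,2,3$, the $j$-th derivative
of $h^3/(pq)$ on $[-H,H]$ is $O(p^{-2\eps}q^{-j})$. Hence
$F_1^{(j)}\ll(qp^{\eps/2})^{-j}$ for all $j$. We apply Poisson
summation modulo $q$. The zero frequency gives the main term, and a
frequency $n\ne0$ contributes $O(H(|n|p^{\eps/2})^{-j})$ for every
$j$.
\end{proof}

For larger denominators we need only an estimate on average. Given
$u\in\{1,3\}$ and $v\in\{1,2\}$, put
$$
\sigma(k,H)=\frac1H\max_{\theta,I}\Bigl|\sum_{h\in I}
\e(\theta h)\,\e_p\bigl(v^2h^3\,\overline{u^3k^2}\bigr)\Bigr|,
$$
where $\theta\in\R$ and $I$ runs over intervals of length at most $H$.

\begin{lemma}\label{lem:Weyl}
For $1\le H<p$ and $K\ge1$ we have
$$
\sum_{K\le k<p/2}\frac{\sigma(k,H)}{k}
\ll\left(H^{-1/4}+\Bigl(\frac{p}{H^3K}\Bigr)^{1/8}\right)(\log p)^2 .
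$$
\end{lemma}

\begin{proof}
Let $k$ run over $K\le k<\min\{2K,p/2\}$. Two Weyl differencing steps
(see~\cite[Lemma~2.3]{Vau}) give
$$
\sigma(k,H)^4\ll\frac1H+\frac1{H^3}\sum_{1\le h_1,h_2\le H}
\min\Bigl\{H,\bigl\|6v^2h_1h_2\,\overline{u^3k^2}/p\bigr\|^{-1}\Bigr\}.
$$
Let $R(M)$ be the number of solutions $(h_1,h_2,k,n)$ of
$$
6v^2h_1h_2\equiv u^3k^2n\pmod p,\qquad 0<|n|\le\min\{M,p/2\}.
$$
We detect this congruence with characters $\chi$ modulo $p$. The two
characters with $\chi^2=\chi_0$ contribute $O(H^2KM/p)$. For the
others we use H\"older's inequality and apply Lemma~\ref{lem:ACZ} to
each of the four sums, noting that $\chi\mapsto\chi^2$ is two-to-one.
Thus
$$
R(M)\ll H^2KM/p+H(KM)^{1/2}(\log p)^2 .
$$
Letting $M$ run over the numbers $2^jp/H\le p$ with $j\ge0$, we obtain
$$
\sum_k\sigma(k,H)^4\ll\frac KH+\frac1{H^3}\sum_M\frac pM\,R(M)
\ll\left(\frac KH+\Bigl(\frac{pK}{H^3}\Bigr)^{1/2}\right)(\log p)^3.
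$$
It remains to apply H\"older's inequality and to sum over dyadic
ranges of $k$.
\end{proof}

\subsection{The real period}

For a weight $w$ and real $y\ne0$, we define
$$
J(y)=\lim_{R\to\infty}J_R(y),\qquad
J_R(y)=\int_{-R}^R\widehat w(yz,y)\,\e(yz^3)\,dz .
$$
Thus $J_R(y)$ is the integral of $w(a,b)\,\e(y(z^3+az+b))$ over $a,b$
and $|z|\le R$, and $J(-y)$ is the complex conjugate of $J(y)$. For
$s>0$ we put
$$
\rho(s)=\re\bigl((1-i)J(s^2)\bigr).
$$

\begin{lemma}\label{lem:J}
We have
$$
|J(y)|+|yJ'(y)|\ll\min\{|y|^{-1/3},|y|^{-1}\}
\qquad\text{and}\qquad\int_0^\infty\rho(s)\,ds=\frac{\Omega_w}2 .
$$
If $w$ is smooth, then $J$ decays faster than any power of $|y|$.
\end{lemma}

\begin{proof}
By the third derivative test, the integral of $\e(y(z^3+az))$ over
$|z|\le R$ is $O(|y|^{-1/3})$, uniformly in $a$ and $R$. Its limit is
an Airy integral, so
$$
J(y)=c_1|y|^{-1/3}\iint w(a,b)\,\e(by)\Ai\bigl(c_2a|y|^{2/3}\bigr)\,da\,db
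$$
with absolute constants $c_1,c_2>0$. This proves the bound for
$|y|\le1$. For $|y|\ge1$ and smooth $w$, the rapid decay of $J$ and
$J'$ follows from that of $\widehat w$ and its derivatives. For
$w=\square$ we have
$$
J(y)=\frac{c_1\sin2\pi y}{\pi c_2\,y|y|}
\int_{-c_2|y|^{2/3}}^{c_2|y|^{2/3}}\Ai(t)\,dt,
$$
and the bound holds because $\Ai$ and its primitive are bounded.

For $\lambda>0$ and real $t$, the Gaussian integral gives
$$
(1-i)\int_0^\infty\exp(-2\pi\lambda s^2)\,\e(ts^2)\,ds
=\tfrac12(t+i\lambda)^{-1/2}.
$$
The function $w(a,b)|z^3+az+b|^{-1/2}$ is integrable on $\R^3$, as one
sees by integrating over $b$ first. Using Fubini's theorem for $J_R$
and then letting $R\to\infty$, we find that
$$
\int_0^\infty\exp(-2\pi\lambda s^2)\rho(s)\,ds
=\frac12\iiint w(a,b)\re\,(z^3+az+b+i\lambda)^{-1/2}\,dz\,da\,db .
$$
As $\lambda\to0$, the quantity $\re\,(t+i\lambda)^{-1/2}$ tends to
$t^{-1/2}$ for $t>0$ and to zero for $t<0$. Dominated convergence
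completes the proof.
\end{proof}

The shape of our main term is given by the function
$$
\Phi_w(T)=T^{-1/2}\sum_{m\ge1}g(m)\,\rho\bigl(mT^{-1/2}\bigr)
\qquad(T>0).
$$

\begin{lemma}\label{lem:Phi}
For all $T>0$ we have
$$
\Phi_w(T)=\frac{\Omega_w}{4\pi^2}\log^+T+O(1).
$$
For $M\ge1$, the terms with $m>M$ contribute
$O(T^{1/2}M^{-1}\log2M)$ to $\Phi_w(T)$.
\end{lemma}

\begin{proof}
For all $M>0$,
\begin{align*}
\Gamma_0(M)=\sum_{m\le M}g(m)
&=\sum_{m_1\le M^{1/2}}\mu^2(m_1)\,m_1
\left(\frac{M}{3m_1^2}+O\bigl(M^{2/3}m_1^{-4/3}\bigr)\right)\\
&=\pi^{-2}M\log^+M+O(M).
\end{align*}
By Lemma~\ref{lem:J},
$|\rho(s)|+|s\rho'(s)|\ll\min\{s^{-2/3},s^{-2}\}$, and the second
assertion follows. Since
$\log^+(sT^{1/2})=\frac12\log^+T+O(|\log s|)$, partial summation gives
$$
\Phi_w(T)=-T^{-1/2}\int_0^\infty\Gamma_0(sT^{1/2})\rho'(s)\,ds
=-\frac{\log^+T}{2\pi^2}\int_0^\infty s\rho'(s)\,ds+O(1).
$$
The last integral equals $-\Omega_w/2$ by Lemma~\ref{lem:J}.
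\end{proof}

\subsection{Conductors}

\begin{lemma}\label{lem:cond}
We have
$$
\sum_{E\in\cE(X)}N_E^{-1/4}\le X^{7/12+o(1)}.
$$
\end{lemma}

\begin{proof}
The curves with $a=0$ contribute $O(X^{1/2})$. Fix $a\ne0$, and write
$|4a^3+27b^2|=nm^2$ with $n$ squarefree. The model is minimal at all
primes greater than $3$, so $N_E\ge n/6$. Let $R$ be the number of
$|b|\le X^{1/2}$ with $Y\le n<2Y$ and $M\le m<2M$, where $Y,M\ge1$ and
$YM^2\ll X$. It suffices to show that $RY^{-1/4}\le X^{1/4+o(1)}$.

We have three bounds for $R$. First, $|b|$ lies in an interval of
length $O(Y^{1/2}M)$, so $R\ll Y^{1/2}M$. Second, for fixed $n$, the
equations $27b^2\pm nm^2=-4a^3$ have at most $X^{o(1)}$ solutions in
our range (see~\cite[Lemma~3.5]{VW}), so $R\le YX^{o(1)}$. Third, for
fixed $m$, the integer $b$ lies in at most $\gcd(a^2,m)X^{o(1)}$
classes modulo $m^2$, so $R\le(X^{1/2}/M+M)X^{o(1)}$.

If $M\le X^{1/4}$, the geometric mean of the first and third bounds is
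$Y^{1/4}X^{1/4+o(1)}$. If $M>X^{1/4}$, the geometric mean of the
second and third is $Y^{1/4}(YM^2)^{1/4}X^{o(1)}$. Both are
sufficient.
\end{proof}

\section{Main Results}

\subsection{The dual sum on average over primes}

Let $u\in\{1,3\}$ and $v\in\{1,2\}$. We insert the Gauss sum formula
$$
\leg np=\frac{\nu_p}{p^{1/2}}\sum_{j\bmod p}\leg jp\e_p(jn)
$$
into the definition of $\tau_p(ua,vb)$, and we put $k=vj$ and $h=ujz$.
This gives
\begin{equation}\label{eq:dual}
\tau_p(ua,vb)=-\frac{\nu_p}{p^{1/2}}
\sum_{\substack{h,k\bmod p\\ k\not\equiv0}}\leg{vk}p
\e_p\bigl(v^2h^3\,\overline{u^3k^2}\bigr)\,\e_p(ah+bk).
\end{equation}
For $B\ge1$ and $K<p$, we define
$$
\Psi_v(p;B,K)=\frac1v\Bigl(\frac Bp\Bigr)^{1/2}
\sum_{0<|k|\le K}G_{k,v}(p)\,J\Bigl(\frac{kB}{vp}\Bigr).
$$
This sum collects the main terms of Lemma~\ref{lem:short}. Namely, let
$A=Z^{1/3}$, $B=Z^{1/2}$ and $q=u^3k^2$. Then~\eqref{eq:rec} and the
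substitution $h=ukBz/(vA)$ show that
\begin{equation}\label{eq:Psi}
\begin{split}
\frac{\nu_pAB}{uvp^{1/2}}\sum_{0<|k|\le K}\leg{vk}p
\frac{C(q,v^2\overline p)}q
\int_\R\widehat w\Bigl(\frac{hA}{up},\frac{kB}{vp}\Bigr)
&\e\Bigl(\frac{v^2h^3}{pq}\Bigr)dh\\
&=\frac{Z^{3/4}}{uv}\,\Psi_v(p;B,K).
\end{split}
\end{equation}

\begin{lemma}\label{lem:avg}
Uniformly for $B\ge1$, $2\le K\le P^{1/4}$ and $P<P'\le2P$, we have
$$
\sum_{P<p\le P'}\bigl(\Psi_v(p;B,K)-\Phi_w(p/B)\bigr)\log p
\ll\frac P{\log P}+P\Bigl(\frac P{BK}\Bigr)^{1/2}\log P .
$$
\end{lemma}

\begin{proof}
We insert the expansion of Lemma~\ref{lem:expand}. The trivial
character contributes to $\Psi_v(p;B,K)$ exactly the terms of
$\Phi_w(p/B)$ with $m\le(K/v)^{1/2}$. By Lemma~\ref{lem:Phi}, the
missing terms account for the second error term.

By Lemma~\ref{lem:J}, $|J(y)|+|yJ'(y)|\ll|y|^{-1/2}$. Hence the
function $t\mapsto(B/t)^{1/2}J(kB/(vt))$ has size and total variation
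$O(|k|^{-1/2})$ on $[P,2P]$. By partial summation, the nontrivial
characters contribute
$$
\ll\sum_{1<f_\chi\le72K}\vartheta^*(2P,\chi)
\sum_{0<|k|\le K}|c_{k,\chi}|\,|k|^{-1/2}\ll\frac P{\log P},
$$
where we have used Lemmas~\ref{lem:BV} and~\ref{lem:expand}.
\end{proof}

We also note that the prime number theorem gives
\begin{equation}\label{eq:PNT}
\sum_{p\le x}\log^+\bigl(p/X^{1/2}\bigr)\log p
=x\log^+\bigl(x/X^{1/2}\bigr)+O(x).
\end{equation}

\subsection{Smooth weights}

\begin{theorem}\label{thm:smooth}
Fix $\eps>0$ and a smooth weight $w$. Uniformly for
$2\le x\le X^{2/3-\eps}$, we have
$$
\frac1x\sum_{p\le x}S_w(p;X)\log p
=-\frac{\Omega_w}{4\pi^2}\,X^{3/4}\log^+\frac x{X^{1/2}}+O(X^{3/4}).
$$
\end{theorem}

\begin{proof}
We may assume that $\eps$ is small. Put $A=X^{1/3}$ and $B=X^{1/2}$.
By~\eqref{eq:dual} and Poisson summation,
$$
S_w(p;X)=-\frac{\nu_pAB}{p^{1/2}}\sum_{\substack{h,k\in\Z\\p\nmid k}}
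\leg kp\e_p\bigl(h^3\overline{k^2}\bigr)\,
\widehat w\Bigl(\frac{hA}p,\frac{kB}p\Bigr).
$$
For $p\le X^{0.49}$ this is $O(1)$, by the rapid decay of
$\widehat w$.

Divide the remaining primes $p\le x$ into ranges $(P,P']$ with
$P=2^jX^{0.49}$ and $P'=\min\{2P,x\}$. Since $X\ge p^{3/2+2\eps}$, we
have
$$
p/A\le p^{1/2-2\eps/3}\qquad\text{and}\qquad p/B\le p^{1/4-\eps}.
$$
With an error $O(1)$, we may therefore restrict to
$|k|\le p^{1+\eps/3}/B$ and insert the factor $\omega(h/H)$, where
$H=p^{1/2-\eps/3}$. For these $k$,
$$
k^2\le p^{1/2-4\eps/3}\qquad\text{and}\qquad
k^2\Bigl(\frac Ap+\frac1H\Bigr)\ll p^{-2\eps/3}.
$$
Thus Lemma~\ref{lem:short}, with $\eps/3$ in place of $\eps$, applies
to the sum over $h$. Using rapid decay again, we remove $\omega(h/H)$
from the resulting integral and extend the sum to $|k|\le P^{1/4}$.
By~\eqref{eq:Psi},
\begin{equation}\label{eq:pointwise}
S_w(p;X)=-X^{3/4}\,\Psi_1(p;B,P^{1/4})+O(1).
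\end{equation}
For $K=P^{1/4}$, the bound in Lemma~\ref{lem:avg} is $O(P/\log P)$.
Summing over $P$, and using Lemma~\ref{lem:Phi} and~\eqref{eq:PNT}, we
obtain the result.
\end{proof}

Let $\phi$ be an even Schwartz function. The explicit formula for the
one-level density of the zeros of $L(s,E)$ contains the term
$$
\cP(a,b;\phi)=-\frac2{\log X}\sum_p\tau_p(a,b)\,\frac{\log p}p\,
\widehat\phi\Bigl(\frac{\log p}{\log X}\Bigr);
$$
see~\cite[Section~4]{Y2}.

\begin{cor}\label{cor:density}
If $w$ is smooth and $\widehat\phi$ has compact support in
$(-\frac23,\frac23)$, then
\begin{align*}
\sum_{a,b\in\Z}&w\left(\frac a{X^{1/3}},\frac b{X^{1/2}}\right)
\cP(a,b;\phi)\\
&=\frac{\Omega_w}{2\pi^2}\,X^{3/4}\log X
\int_{1/2}^\infty\bigl(t-\tfrac12\bigr)\widehat\phi(t)\,dt+O(X^{3/4}).
\end{align*}
\end{cor}

\begin{proof}
By partial summation, the left side equals
$$
-2\int_0^\infty\Bigl(X^{-t}\sum_{p\le X^t}S_w(p;X)\log p\Bigr)
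\Bigl(\widehat\phi(t)-\frac{\widehat\phi\,'(t)}{\log X}\Bigr)dt,
$$
and we apply Theorem~\ref{thm:smooth}.
\end{proof}

\subsection{Curves ordered by height}

In this subsection $w=\square$. For $Z\ge1$, $u\in\{1,3\}$ and
$v\in\{1,2\}$, put
$$
T_{u,v}(p;Z)=\sum_{\substack{|a|\le Z^{1/3}\\u\mid a}}\
\sum_{\substack{|b|\le Z^{1/2}\\v\mid b}}\tau_p(a,b).
$$

\begin{lemma}\label{lem:box}
For all $p$ and $Z\ge1$ we have
\begin{equation}\label{eq:boxbound}
T_{u,v}(p;Z)\ll\bigl(p^{5/4}Z^{1/8}+p^{1/2}Z^{1/3}\bigr)(\log p)^2 .
\end{equation}
If $1\le Z\le X$ and $X^{0.49}\le p\le X^{0.505}$, then
\begin{equation}\label{eq:boxasymp}
T_{u,v}(p;Z)=-\frac{Z^{3/4}}{uv}\,\Psi_v\bigl(p;Z^{1/2},X^{1/13}\bigr)
+O\bigl(X^{0.731}+X^{0.622}Z^{1/8}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $A=Z^{1/3}$, $B=Z^{1/2}$ and $D_L(\xi)=\sum_{|n|\le L}\e(n\xi)$.
By~\eqref{eq:dual},
\begin{equation}\label{eq:T}
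T_{u,v}(p;Z)=-\frac{\nu_p}{p^{1/2}}
\sum_{\substack{|h|,|k|<p/2\\k\ne0}}\leg{vk}p
\e_p\bigl(v^2h^3\,\overline{u^3k^2}\bigr)
D_{A/u}\Bigl(\frac hp\Bigr)D_{B/v}\Bigl(\frac kp\Bigr).
\end{equation}
We have $D_{B/v}(k/p)\ll p/|k|$ and
$D_{A/u}(h/p)\ll\min\{A,p/|h|\}$. If $A>p/2$, these bounds already
give~\eqref{eq:boxbound}, so we assume that $A\le p/2$.

On $|h|\le p/(2A)$, the function $D_{A/u}(h/p)$ has size and total
variation $O(A)$. On a range $H'<|h|\le\min\{2H',p/2\}$, it is a sum
of two terms, each a linear phase times a function of size and total
variation $O(p/H')$. Partial summation and Lemma~\ref{lem:Weyl}
therefore show that the terms of~\eqref{eq:T} with $|k|\ge K$
contribute
\begin{equation}\label{eq:ktail}
\ll p^{5/4}\bigl(A^{1/4}+A^{3/8}K^{-1/8}\bigr)(\log p)^2 .
\end{equation}
The choice $K=1$ proves~\eqref{eq:boxbound}.

To prove~\eqref{eq:boxasymp}, put $K=X^{1/13}$ and $H=X^{0.24}$. We
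make the following changes to~\eqref{eq:T}, in order.
\begin{itemize}
\item We discard the terms with $|k|>K$. By~\eqref{eq:ktail}, the
error is $O(X^{0.715}+X^{0.622}Z^{1/8})$.

\item We insert the factor $\omega(h/H)$. Only ranges with
$H'\ge H/2$ are affected, so the argument above bounds the error by
$$
\ll p^{3/2}\bigl(H^{-1/4}+(p/H^3)^{1/8}\bigr)(\log p)^2\ll X^{0.731}.
$$

\item We replace $D_{A/u}(h/p)D_{B/v}(k/p)$ by
$\frac{AB}{uv}\,\widehat w\bigl(\frac{hA}{up},\frac{kB}{vp}\bigr)$.
Since $D_L(\xi)=\int_{-L}^L\e(t\xi)\,dt+O(1)$ for $|\xi|\le1/2$, the
error is $O(p^{-1/2}HKX^{1/2})=O(X^{0.6})$.

\item We apply Lemma~\ref{lem:short} to the sum over $h$, with
$q=u^3k^2$ and $\eps=1/200$. This is permissible because
$q\le H\le p^{0.495}$, $qp^{\eps}\ll X^{0.1565}$ and
$A/p+1/H\ll X^{-0.1565}$. The error is $O(1)$.

\item We remove $\omega(h/H)$ from the resulting integral. On the
range $|h|\asymp H'\gg H$, the amplitude has size and total variation
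$O(p^2/(|k|H'))$, and the two phases $v^2h^3/(pq)\pm hA/(up)$ have
second derivative of size $H'/(pk^2)$. By the second derivative test
and the bound $|C(q,c)|\le q$, the error is
$O(p^2KH^{-3/2})=O(X^{0.727})$.
\end{itemize}
Now~\eqref{eq:Psi} gives~\eqref{eq:boxasymp}.
\end{proof}

Let $\cF(X)$ be the union of the twelve families $\cF_{r,t}(X)$, that
is, the set of curves in $\cE(X)$ with $3\nmid a$ and $2\nmid b$. Put
$$
\kappa_\cE=\frac1{\zeta(9)}\qquad\text{and}\qquad
\kappa_\cF=\frac13\prod_{\ell>3}\bigl(1-\ell^{-9}\bigr).
$$

\begin{theorem}\label{thm:sharp}
Let $\cG$ be $\cE$ or $\cF$. Uniformly for $2\le x\le X^{0.505}$, we
have
$$
\frac1x\sum_{p\le x}\log p\sum_{E\in\cG(X)}\tau_p(E)
=-\frac{\kappa_\cG\,\Omega_\square}{4\pi^2}\,
X^{3/4}\log^+\frac x{X^{1/2}}+O(X^{3/4}).
$$
\end{theorem}

\begin{proof}
We give the proof for $\cF$. For $\cE$, one takes only $u=v=1$ and
omits the condition $\gcd(d,6)=1$.

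We have $\tau_p(d^4a,d^6b)=\tau_p(a,b)$ if $p\nmid d$, and
$\tau_p(d^4a,d^6b)=\tau_p(0,0)=0$ if $p\mid d$. The $O(X^{1/6})$
singular equations in the box have $|\tau_p|\le1$. By M\"obius
inversion,
$$
\sum_{E\in\cF(X)}\tau_p(E)=\sum_{u\mid3,\ v\mid2}\mu(uv)
\sum_{\substack{d\le X^{1/12}\\\gcd(d,6)=1,\ p\nmid d}}
\mu(d)\,T_{u,v}\Bigl(p;\frac X{d^{12}}\Bigr)+O(X^{1/6}).
$$
In particular, \eqref{eq:boxbound} shows that for every $p$,
\begin{equation}\label{eq:crude}
\sum_{E\in\cG(X)}\tau_p(E)
\ll\bigl(p^{5/4}X^{1/8}+p^{1/2}X^{1/3}\bigr)(\log p)^2 .
\end{equation}
This is $O(X^{3/4})$ for $p\le X^{0.49}$. For
$X^{0.49}<p\le X^{0.505}$, we use~\eqref{eq:boxasymp} when
$d\le X^{1/60}$ and~\eqref{eq:boxbound} for larger $d$. We obtain
\begin{align*}
\sum_{E\in\cF(X)}\tau_p(E)=-X^{3/4}\sum_{u\mid3,\ v\mid2}
\frac{\mu(uv)}{uv}\sum_{\substack{d\le X^{1/60}\\\gcd(d,6)=1}}
\frac{\mu(d)}{d^9}\,&\Psi_v\Bigl(p;\frac{X^{1/2}}{d^6},X^{1/13}\Bigr)\\
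&+O(X^{0.748}).
\end{align*}
We sum over $p$ in dyadic ranges, as in the proof of
Theorem~\ref{thm:smooth}. The bound in Lemma~\ref{lem:avg} is
$O(d^3P)$, and by Lemma~\ref{lem:Phi},
$$
\Phi_\square\bigl(pd^6/X^{1/2}\bigr)
=\frac{\Omega_\square}{4\pi^2}\log^+\bigl(p/X^{1/2}\bigr)+O(\log2d).
$$
Both errors are summable against $d^{-9}$. We complete the sum over
$d$ in the main term and apply~\eqref{eq:PNT}.
\end{proof}

\subsection{The Ratios Conjecture}

We need only a weak form of the conjecture. We say that a family $\cG$
\emph{admits the exponent} $\delta$ if there is a function $\cA$,
independent of $X$, with the following properties for every
sufficiently small fixed $\eps>0$:
\begin{itemize}
\item $\cA(\alpha,\gamma)$ is holomorphic and bounded for
$|\re\alpha|\le\frac14-\eps$ and $\eps\le\re\gamma\le\frac14-\eps$;
\item the formula~\eqref{eq:ratios} holds uniformly for
$\eps\le\re\alpha,\re\gamma\le3\eps$ and
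$|\im\alpha|,|\im\gamma|\le X^\eps$.
\end{itemize}

\begin{theorem}\label{thm:ratios}
Assume the Riemann Hypothesis for the $L$-functions of elliptic curves
over $\Q$, and let $\delta>1/12$. Then $\cE$ does not admit the
exponent $\delta$, and at least one of the twelve families $\cF_{r,t}$
does not admit it.
\end{theorem}

\begin{proof}
Write $-L'/L(s,E)=\sum_n\Lambda_E(n)n^{-s}$. Fix a smooth function
$V\ge0$, supported in $[\frac12,1]$ and not identically zero, with
Mellin transform $\widetilde V$. For $2\le P\le X$ we put
$$
\cM_\cG(X,P)=\frac1{\#\cG(X)}\sum_{E\in\cG(X)}
\sum_n\frac{\Lambda_E(n)}{n^{1/2}}\,V\Bigl(\frac nP\Bigr).
$$
By the Riemann Hypothesis, the inner sum equals
$$
-\frac1{2\pi i}\int_{\re s=2\eps}
\frac{L'}L\bigl(\tfrac12+s,E\bigr)\widetilde V(s)P^s\,ds,
$$
and $L'/L\ll\log(X(2+|s|))$ on this line.

Suppose that $\cG$ admits the exponent $\delta$. We
differentiate~\eqref{eq:ratios} with respect to $\alpha$ at
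$\alpha=\gamma=s$, using Cauchy's formula on the circle
$|\alpha-s|=\eps$. Since $\cH(-s,s)=0$, for $\re s=2\eps$ and
$|\im s|\le X^\eps/2$ we obtain
\begin{align*}
\frac1{\#\cG(X)}\sum_{E\in\cG(X)}&\frac{L'}L\bigl(\tfrac12+s,E\bigr)\\
&=R_1(s)+\frac{R_2(s)}{\#\cG(X)}\sum_{E\in\cG(X)}W_EN_E^{-s}
+O(X^{-\delta}).
\end{align*}
Here $R_1$ is bounded on $\re s=2\eps$ and independent of $X$, while
$$
R_2(s)=-(2\pi)^{2s}\,\frac{\Gamma(1-s)}{\Gamma(1+s)}\,
\zeta(1+2s)\,\cA(-s,s)
$$
is holomorphic and bounded for $2\eps\le\re s\le\frac14-\eps$. We
integrate against $\widetilde V(s)P^s$. The range $|\im s|>X^\eps/2$
is negligible on both sides, because $\widetilde V$ decays rapidly. In
the term containing $R_2$, we move the contour to
$\re s=\frac14-\eps$ and use Lemma~\ref{lem:cond} together with
$N_E\ll X$. This yields
\begin{equation}\label{eq:indep}
\cM_\cG(X,P)=m_\cG(P)
+O\bigl(X^{2\eps}\bigl(X^{-\delta}+(P/X)^{1/4}\bigr)\bigr),
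\end{equation}
where $m_\cG(P)\ll P^{2\eps}$ does not depend on $X$.

We have $\#\cF_{r,t}(X)/\#\cF(X)=\frac1{12}+O(X^{-1/3})$. Hence,
if~\eqref{eq:indep} holds for all twelve families $\cF_{r,t}$, then it
holds for $\cF$. It therefore suffices to refute~\eqref{eq:indep} for
$\cG=\cE$ and $\cG=\cF$. Take $P=X^{0.505}$. If $\eps$ is small
enough, then~\eqref{eq:indep} implies that
\begin{equation}\label{eq:diff}
\cM_\cG(X,P)-\cM_\cG(X^2,P)\ll X^{-1/12}.
\end{equation}
We now evaluate the left side directly. Let $Y$ be $X$ or $X^2$.

Cubes and higher powers of primes contribute
$O(P^{-1/6})=O(X^{-1/12})$ to $\cM_\cG(Y,P)$.

Next, let $n=p^2$, so that $p\asymp P^{1/2}$. The quantity
$\Lambda_E(p^2)/\log p$ is bounded, and it equals $\tau_p(a,b)^2/p-2$
when $p\nmid4a^3+27b^2$. If $p\nmid a$, the congruence
$z_1^3+az_1\equiv z_2^3+az_2\pmod p$ has $2p+O(1)$ solutions, and
hence
$$
\sum_{b\bmod p}\tau_p(a,b)^2=p\,(2p+O(1))-p^2=p^2+O(p).
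$$
For each such $a$, apart from at most two singular values, the
indicator function of the admissible $b$ is a signed sum of the
indicator functions of $Y^{o(1)}$ progressions with differences
coprime to $p$. So the sum of $\Lambda_E(p^2)/\log p+1$ over these $b$
is at most $(Y^{1/2}/p+p)Y^{o(1)}$ in absolute value. The curves with
$p\mid a$ form a proportion $O(1/p)$ of the family. It follows that
squares of primes contribute
$$
-\sum_p\frac{\log p}p\,V\Bigl(\frac{p^2}P\Bigr)+O(X^{-1/5})
$$
to $\cM_\cG(Y,P)$. The main term is the same for both values of $Y$.

Finally, $\Lambda_E(p)=p^{-1/2}\tau_p(E)\log p$. By~\eqref{eq:crude},
the primes contribute $O(X^{-1/2})$ to $\cM_\cG(X^2,P)$. By
Theorem~\ref{thm:sharp} and partial summation, they contribute
$$
-\frac{\kappa_\cG\,\Omega_\square}{4\pi^2}\,\frac{X^{3/4}}{\#\cG(X)}
\left(\frac{\log X}{200}\int_0^\infty V(t)\,\frac{dt}t+O(1)\right)
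$$
to $\cM_\cG(X,P)$. Since $\Omega_\square>0$, the left side
of~\eqref{eq:diff} has exact order $X^{-1/12}\log X$. This is a
contradiction.
\end{proof}

\section{Further Remarks}

The argument also describes how the bias sets in. For smooth $w$ and
fixed $0<T_1<T_2$, the formula~\eqref{eq:pointwise},
Lemma~\ref{lem:avg} and the prime number theorem give
$$
\lim_{X\to\infty}X^{-5/4}
\sum_{T_1X^{1/2}<p\le T_2X^{1/2}}S_w(p;X)\log p
=-\int_{T_1}^{T_2}\Phi_w(T)\,dT .
$$
Thus the mean trace has a limiting profile at the scale
$p\asymp X^{1/2}$. This differs from the murmurations studied by Sawin
and Sutherland~\cite{SS}, which occur at $p\asymp X$ and require the
traces to be weighted by root numbers.

There is a heuristic explanation for the sign and size of the bias,
which we have not used. If $z^3+az+b$ is a nonzero square for an
integer $z$, then this value of $z$ contributes $-1$ to $\tau_p(a,b)$
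for almost every $p$. The expected weighted number of such triples
$(a,b,z)$ is $\frac12\Omega_wX^{3/4}$, and rational values of $z$
suggest a further logarithmic factor. When $p$ is well below
$X^{1/2}$, the sum over $b$ is complete and cancels this effect.

Theorem~\ref{thm:ratios} concerns only the error term
in~\eqref{eq:ratios}, and it is consistent with the Katz--Sarnak
density conjecture. We do not know whether $\cE$ admits some positive
exponent $\delta\le1/12$, nor whether still larger secondary terms
appear for $x>X^{2/3}$.

\end{document}
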